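\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}\newcommand{\C}{{\mathbb C}}\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aa}{{\cal A}}\newcommand{\Ee}{{\cal E}}\newcommand{\Hh}{{\cal H}}
\newcommand{\Jj}{{\cal J}}\newcommand{\Mm}{{\cal M}}\newcommand{\Oo}{{\cal O}}
\newcommand{\Pp}{{\cal P}}\newcommand{\Ss}{{\cal S}}\newcommand{\Uu}{{\cal U}}
\newcommand{\p}{\partial}\newcommand{\op}{\overline{\partial}}
\newcommand{\om}{\omega}\newcommand{\la}{\lambda}\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}\newcommand{\De}{\Delta}\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}\newcommand{\si}{\sigma}\newcommand{\Si}{\Sigma}
\newcommand{\Symp}{{\rm Symp}}\newcommand{\Mod}{{\rm Mod}}\newcommand{\Crit}{{\rm Crit}}
\newcommand{\proof}[1]{\noindent{\bf Proof#1:\ }}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}}
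\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Families of symplectic curves in $\C P^2$\\ and in rational ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

We compare the space of embedded symplectic surfaces of degree $d\ge4$ in $\C P^2$ with its subspace of nonsingular algebraic curves. The inclusion is shown to induce isomorphisms on $\pi_j$ for $j\le 3$ and a surjection on $\pi_4$. In particular, the symplectic mapping class group of $\C P^2$ relative to a smooth curve is the orbifold fundamental group of the moduli space of plane curves of that degree. On the other hand, the inclusion is not a weak homotopy equivalence for any $d\ge7$. The comparison also holds for curves that avoid the negative section of a rational ruled surface. It is proved by approximating the Cauchy--Riemann equation by one whose solutions have complex analytic singularities, and applying stratified Morse theory.

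\section{Introduction}

Much of our knowledge of symplectomorphism groups in dimension $4$ comes from comparing symplectic surfaces with complex curves. The model case is $S^2\times S^2$. Its compatible almost complex structures fall into strata $\Jj_k$ according to the class $A-kF$ of the negative sphere, where $A,F$ are the classes of the factors, and McDuff [M2] describes how these strata fit together. For $k\ge1$ the stratum $\Jj_k$ has the homotopy type of the space of symplectic spheres in this class. By Abreu [A] and Abreu--McDuff [AM], the stabilizer of such a sphere has the homotopy type of the automorphism group of a Hirzebruch surface; see also [AGK]. Thus, up to homotopy, symplectic families of these pairs are the same as algebraic families. We ask how far this persists for curves of arbitrary genus.

Let $\Ss_d$ be the space of closed embedded symplectic surfaces of degree $d$ in $\C P^2$, with the $C^\infty$ topology. Let $\Uu_d\subset\Ss_d$ consist of the nonsingular algebraic curves.

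\begin{thm}\label{main}
(i) For every $d\ge4$ the map $\pi_j(\Uu_d)\to\pi_j(\Ss_d)$ is bijective for $j\le3$ and surjective for $j=4$.

\noindent(ii) For every $d\ge7$ the inclusion $\Uu_d\to\Ss_d$ is not a weak homotopy equivalence.
\end{thm}

The case $j=0$ is the symplectic isotopy problem. It was treated by Gromov [G] for $d\le2$, by Sikorav [Si] for $d=3$, by Shevchishin [Sh] for $d\le6$ and by Siebert--Tian [ST] for $d\le17$; see [AB] for a recent account. Our argument assumes no isotopy theorem. Its purpose is to reach the groups $\pi_j$ with $j\ge1$, since these are the ones that govern symplectomorphisms.

To explain this, fix $C\in\Uu_d$ and let $G_d$ be the group of symplectomorphisms of $\C P^2$ that take $C$ to itself. Let $\Mm_d$ be the homotopy quotient of $\Uu_d$ by ${\rm PGL}(3,\C)$, that is, the homotopy type of the moduli orbifold of smooth plane curves.

\begin{cor}\label{group}
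For $d\ge4$, symplectic monodromy gives isomorphisms
$$\pi_{j+1}(\Mm_d)\;\cong\;\pi_j(G_d),\qquad j=0,1,2.$$
In particular, $\pi_0(G_d)$ is finitely presented, and is generated by the monodromies of nodal degenerations. For $d\ge7$ the spaces $BG_d$ and $\Mm_d$ are not weakly homotopy equivalent.
\end{cor}

The problem of whether algebraic monodromy accounts for all symplectic mapping classes goes back to Donaldson [Do] and Seidel [Se]. For the pairs $(\C P^2,C)$, which are of logarithmic general type, the corollary shows that it accounts for the relations as well as the generators. The group $\pi_0(G_d)$ is the quotient of $\pi_1(\Uu_d)$ by the image of $\pi_1({\rm PGL}(3,\C))=\Z/3$, and L\"onne [L] has given an explicit presentation of $\pi_1(\Uu_d)$.

We do not determine the first degree in which $\Uu_d$ and $\Ss_d$ differ, nor whether they differ when $4\le d\le6$. The number $4$ in part (i) comes from a count of weights in \S4.3, and we have no reason to think it sharp.

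\subsection*{Ruled surfaces}

We deduce part (i) from a statement about ruled surfaces. Let $Y$ be the total space of $\Oo(n)\to\PP^1$, where $n\ge1$. Let $X=Y\cup E$ be the Hirzebruch surface obtained by adding a section $E$ at infinity, so that $E\cdot E=-n$. Give $X$ any ${\rm U}(2)$-invariant K\"ahler form $\om$. When $n=2k$ this is $S^2\times S^2$ with a structure in $\Jj_k$, and $E$ is the sphere in class $A-kF$. Let $\Ss$ be the space of closed embedded symplectic surfaces in $Y$ homologous to $d$ times the zero section, and $\Uu$ the subspace of complex curves.

\begin{thm}\label{ruled}
For all $n\ge1$ and $d\ge4$ the pair $(\Ss,\Uu)$ is $4$-connected.
\end{thm}

In \S2 we prove Theorems~\ref{ruled} and \ref{main}(i), postponing three analytic statements. Theorem~\ref{main}(ii) is proved in \S3 by constructing a large torus of symplectic curves. The analysis is carried out in \S4. The description of curves by Weierstrass polynomials is taken from Siebert--Tian [ST]. The topological tools are those developed for Lefschetz theorems by Hamm--L\^e [HL] and Goresky--MacPherson [GM].

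\section{Main ideas}

Throughout, $D$ is a closed disc of dimension $j\ge0$. To say that a pair is $k$-connected means that, for $j\le k$, every map of $(D,\p D)$ into it can be {\it compressed}, that is, deformed rel boundary into the subspace.

\subsection{Reduction to fibered curves}

Let $\pi:X\to\PP^1$ be the ruling. Trivialize $Y$ over $\C$, with base coordinate $z$ and fiber coordinate $u$. Near the fiber $L$ over $\infty$ we use the coordinates $1/z$ and $u/z^n$. For $\nu\in C^\infty_c(\C^2,\C)$ let $J_\nu$ be the almost complex structure on $Y$ with $(1,0)$-forms $dz$ and $du-\nu\,d\bar z$. A local section is $J_\nu$-holomorphic exactly when $\p u/\p\bar z=\nu(z,u)$.

Let $\Hh$ be the space of pairs $(\nu,C)$, where $C\subset Y$ is a closed embedded $J_\nu$-holomorphic curve of degree $d$ over $\PP^1$. We topologize it as the direct limit over the supports of $\nu$. It contains $\Uu$ as the subset $\nu=0$. The following is proved in \S4.1.

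\begin{lemma}\label{reduce}
If $(\Hh,\Uu)$ is $k$-connected, then so is $(\Ss,\Uu)$.
\end{lemma}

Let $\Pp\cong\C^d$ be the space of monic polynomials of degree $d$. Those with exactly $d-c$ distinct roots form a complex submanifold $\Pp_c$ of codimension $c$. Intersection with $L$ defines a map $e:\Hh\to\Pp$.

By Hofer--Lizan--Sikorav [HLS], a real linear Cauchy--Riemann operator on a line bundle of degree $>2g-2$ over a surface of genus $g$ is surjective. The normal bundle of $C$ has degree $2g-2+(n+2)d$, so this applies even after twisting down by $C\cap L$. Hence the part of $\Hh$ over any finite dimensional space of functions $\nu$ is a manifold on which $e$ is a submersion. By the implicit function theorem, a compact family in $\Hh$ can be deformed into one of these manifolds, without changing $e$ or moving the members in $\Uu$. For $S\subset\Pp$ write $\Hh_S=e^{-1}(S)$ and $\Uu_S=\Uu\cap\Hh_S$.

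\begin{prop}\label{key}
(a) For every complex submanifold $S\subset\Pp$ the pair $(\Hh_S,\Uu_S)$ is $2$-connected.

\noindent(b) For $S=\Pp_0$ it is $4$-connected.
\end{prop}

\proof{ of Theorem~\ref{ruled}}
By (a) with $S=\Pp$, the space $\Hh$ is connected and has the same fundamental group as $\Uu$. Take homology with coefficients in any local system on $\Hh$, and put $S_c=\Pp_0\cup\dots\cup\Pp_c$. The Thom isomorphism, applied in the manifolds just described, gives in the limit exact sequences
$$
H_j(\Hh_{S_{c-1}},\Uu_{S_{c-1}})\to H_j(\Hh_{S_c},\Uu_{S_c})\to H_{j-2c}(\Hh_{\Pp_c},\Uu_{\Pp_c}).
$$
For $c\ge1$ and $j\le4$ the last group vanishes by (a). Starting from (b), we find that $H_j(\Hh,\Uu)=0$ for $j\le4$. The relative Hurewicz theorem for the universal covers shows that $(\Hh,\Uu)$ is $4$-connected. Now apply Lemma~\ref{reduce}.\QED

\proof{ of Theorem~\ref{main}(i)}
Take $n=1$, so that $Y=\C P^2-\{p\}$. Let $\Ss^p,\Uu^p$ consist of the elements of $\Ss_d,\Uu_d$ that miss $p$. The surfaces in a family $(D,\p D)\to(\Ss^p,\Uu^p)$ all miss some closed ball $B$ about $p$. Choose $\om$ to be the Fubini--Study form outside $B$. There is a radial symplectic embedding $\iota:(Y,\om)\to\C P^2-\{p\}$ equal to the identity outside $B$. For $j\le4$, compress the family into $\Uu$ by Theorem~\ref{ruled}, and then shrink the fibers of $Y$ until the resulting algebraic curves miss $B$. Applying $\iota$ to this homotopy shows that $(\Ss^p,\Uu^p)$ is $4$-connected.

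Next consider the spaces $\widehat\Uu\subset\widehat\Ss$ of pairs $(C,p)$ with $p\notin C$. They fiber over $\C P^2$ with fibers $\Uu^p\subset\Ss^p$, so $(\widehat\Ss,\widehat\Uu)$ is $4$-connected. But $\widehat\Ss\to\Ss_d$ is also a fiber bundle with nonempty fibers, and $\widehat\Uu$ is its restriction to $\Uu_d$. Hence $(\Ss_d,\Uu_d)$ is $4$-connected.\QED

\proof{ of Corollary~\ref{group}}
Families of symplectic surfaces are locally induced by families of symplectomorphisms (see [ST]). Since $\Ss_d$ is connected, there is a fibration $G_d\to\Symp(\C P^2)\to\Ss_d$. Gromov [G] showed that $\Symp(\C P^2)\simeq{\rm PU}(3)$. Therefore $BG_d$ is the homotopy quotient of $\Ss_d$ by ${\rm PU}(3)$, and $\Mm_d\to BG_d$ is $4$-connected. The group $\pi_1(\Uu_d)$ is finitely presented and generated by meridians of the discriminant. The last assertion is proved in \S3.\QED

The rest of \S2 proves Proposition~\ref{key}. We treat both parts together by setting
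$$
(k,l)=(2,1)\ \mbox{ in case (a)},\qquad (k,l)=(4,0)\ \mbox{ in case (b)}.
$$
We may start from a family of the following kind; see \S4.1.

\begin{lemma}\label{normal}
Every map $(D,\p D)\to(\Hh_S,\Uu_S)$ is homotopic, as a map of pairs, to a smooth family $(\nu_y,C_y)$ with the following properties: $\nu_y=0$ for $y$ near $\p D$, and $\nu$ vanishes near the set of points in $D\times Y$ at which $C_y$ is tangent to a fiber.
\end{lemma}

Fix such a family with $j\le k$, and set $\nu_y=0$ for $y\in\R^j-D$.

\subsection{An equation for polynomials}

We describe a curve as the zero set $C_f$ of
$$f=u^d+a_1(z)u^{d-1}+\dots+a_d(z),$$
where $a_i$ is a section of $\Oo(in)$. The equations $\p u_i/\p\bar z=\nu(z,u_i)$ for the roots give an equation for $f$. As Siebert and Tian observe, its coefficients are in general only H\"older continuous where roots collide. We therefore alter it so that nearby roots move together.

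For $I\subset\{1,\dots,d\}$ let $P_I:\C^d\to\C^d$ replace the coordinates in $I$ by their mean, and put $q_I=1-P_I$.

\begin{lemma}\label{R}
There is a smooth map $R:\C^d\to\C^d$ commuting with permutations, and a constant $c_0$, such that:

\noindent(i) $|R(u)-u|\le c_0$ and $|dR|\le c_0$;

\noindent(ii) $R(u)_i=u_i$ if $|u_i-u_{i'}|\ge c_0$ for all $i'\ne i$;

\noindent(iii) if $q_Iu^1=0$, then $R=R\circ P_I$ near $u^1$.
\end{lemma}
\proof{}
Choose $0=\de_1<\de_2\ll\dots\ll\de_d$, and a cutoff $\chi$ equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Set
$$
R_m(u)=u-\sum_{|K|=m}\chi(|q_Ku|/\de_m)\,q_Ku,\qquad R=R_d\circ\dots\circ R_2 .
$$
Only (iii) needs proof, and we may suppose $|I|\ge2$. Put $u^m=R_m(u^{m-1})$, and call an $m$-element set $K$ active if $|q_Ku^{m-1}|\le2\de_m$. Let $I_1=I$. Let $I_m$ be the smallest set that contains $I_{m-1}$ and contains every active $m$-element set meeting it.

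Two facts follow by induction. The coordinates of $u^m$ in $I_m$ have diameter at most $c(d)\de_m$. Also, if two points near $u^1$ differ by an element of ${\rm im}\,q_I$, their images under $R_m\circ\dots\circ R_2$ differ by an element of ${\rm im}\,q_{I_m}$.

Take the first $m$ with $|I_m|\le m$. Then $I_m=I_{m-1}$ has exactly $m$ elements and meets no other active $m$-element set. Since $\de_{m-1}\ll\de_m$, its cutoff equals $1$ near $u^{m-1}$. Thus $R_m$ averages over $I_m$, and the two images coincide.\QED

Put $R^\eps(u)=\eps R(u/\eps)$, and consider the vector field on $\C^d$ with components $\nu_y(z,R^\eps(u)_i)$. Near any polynomial in $\Pp$ the roots fall into clusters, one for each distinct root, and the corresponding factorization gives holomorphic coordinates on $\Pp$. By (iii) and symmetry, our field translates each cluster rigidly, with a velocity that is a smooth function of the means of the clusters. It therefore descends to a smooth vector field $B_y(z,\cdot)$ on $\Pp$.

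An {\it auxiliary field} is a smooth vector field $v(z,\cdot)$ on $\Pp$ with compact support in $\C\times\Pp_0$. We let $v$ range over a finite dimensional space $V$ of these, and study the equation
\begin{equation}\label{eq}
\p f/\p\bar z=t\,B_y(z,f)+v(z,f),\qquad (y,t,v)\in\R^j\times\R\times V .
\end{equation}

Solutions are holomorphic near $z=\infty$. Let $b(f)$ be the $l$-jet of $f$ there. Let $\Ee$ be the complex manifold of $l$-jets whose constant term lies in $S$ and whose curve is nonsingular along $L$. In case (b) this is just $\Pp_0$. We consider only solutions with $b(f)\in\Ee$.

Let $p=(z_p,u_p)\in C_f$, and suppose $u_p$ is a root of multiplicity $m$. For $z$ near $z_p$ let $u_1,\dots,u_m$ be the nearby roots and $\hat u(z)$ their mean. Since the right side of (\ref{eq}) translates this cluster, the centered polynomial
$$
F_p(z,u)=\prod_{i=1}^m\bigl(u-u_i(z)+\hat u(z)\bigr)
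$$
is holomorphic. So near $p$, the set $C_f$ is a complex curve translated by the smooth section $\hat u$. This has three consequences.

First, the discriminant of $f$ is locally a nonvanishing function times a holomorphic one. It is not identically zero near $\infty$, so it has finitely many zeros.

Second, $C_f$ has finitely many singular points, and each is a complex plane curve singularity. Let $\mu$ be the sum of their Milnor numbers $\mu_p$. The polynomials $F_p$ vary smoothly with the solution. By versality we obtain, on nearby solutions, a smooth classifying map
$$
\ka:\ \{\mbox{solutions}\}\to{\rm Def}=\prod_p{\rm Def}(F_p)
$$
to the base of the semiuniversal deformation of these singularities. Its derivative takes a variation to the classes of the $\dot F_p$ in the Tjurina algebras $\Oo/(F_p,\p_zF_p,\p_uF_p)$.

Third, if $C_f$ is nonsingular then $(\nu',C_f)\in\Hh_S$ for some $\nu'$. Indeed, one patches the local functions $\p\hat u/\p\bar z$ by a partition of unity. This can be done smoothly in families, with $\nu'=0$ when $t=0$ and $v=0$.

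To obtain compactness, put $|f|^2=1+\sum|a_i|^2$, using the standard Hermitian metrics, and
$$\Theta(f)=\int_{\PP^1}\log|f|^2 .$$
Choose a smooth proper function $\varphi:\R^j\times\Ee\to[0,\infty)$. Given $\de>0$ and a Euclidean norm on $V$, set
$$
\rho=(t^2+|v|^2)^{1/2},\qquad h=\rho+\de\,\Theta(f)+\de\,\varphi(y,b(f)).
$$
Let $M$ be the set of solutions $(y,t,v,f)$ with $h<4$, and let $W\subset M$ be the set where $C_f$ is nonsingular. Let $M_0$ and $W_0$ be their subsets $\rho=0$. Thus $M_0$ is open in $\R^j\times\Aa$, where $\Aa$ is the complex manifold of holomorphic $f$ with $b(f)\in\Ee$. The next result is proved in \S4.3.

\begin{prop}\label{moduli}
One can choose $\de$, $\eps$, $V$ and its norm so that:

\noindent(i) $M$ is a manifold, $M_0$ is a submanifold, $h:M\to[0,4)$ is proper, and the local maps $\ka:M\to{\rm Def}$ are submersions;

\noindent(ii) the family $C_y$ is given by a map $(D,\p D)\to(W,W_0)$ with image in $\{h\le2\}$;

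\noindent(iii) at each point with $\rho>0$ and $\mu\le k$ there is a tangent vector $\tau$ such that
$$d\ka(\tau)=0,\qquad d\rho(\tau)=-1,\qquad dh(\tau)\le0 .$$
These vectors are bounded over each compact subset of $M$.
\end{prop}

\subsection{The stratification of the moduli space}

We use the following facts about plane curve singularities; see [GLS]. Versality is an open condition. The $\mu$-constant locus in ${\rm Def}$ is smooth, and its tangent space is given by the equisingularity ideals, which contain the Tjurina ideals. A simple singularity contributes $\mu_p$ to its codimension, and any other contributes at least $8$. Thus $\mu>k$ forces the codimension to exceed $k$. If $\mu\le4$, only the types $A_1,\dots,A_4,D_4$ occur.

Give ${\rm Def}$ the canonical complex analytic Whitney stratification refining the partition by $\mu$. By openness of versality, its germ at a point depends, up to a smooth factor, only on the singularities of the fiber. Hence the pullbacks by the submersions $\ka$ fit together to a Whitney stratification of $M$. Its open stratum is $W$, and the vectors $\tau$ are tangent to strata.

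We need two results from [GM]. The first is the nonproper form of stratified Morse theory (Part I, Chapter 10 and Part II, Chapters 3, 4). The second is the local Lefschetz theorem (Part II, \S1.3; also [HL]).

\smallskip\noindent{\bf (A)} Suppose that a Whitney stratified manifold is locally the product of $\R^m$ with a complex analytic stratification of a domain in $\C^N$. Suppose its open stratum $W$ is locally the complement of a complex hypersurface. Then stratified Morse functions are dense. When a proper Morse function passes a critical point on a stratum of complex codimension $c$, its sublevel set in $W$ changes, up to homotopy, by attaching cells of dimension $\ge c$.

\smallskip\noindent{\bf (B)} Let $\De\subset(\C^N,0)$ be a Whitney stratified hypersurface germ. Let $\Lambda$ be a complex linear subspace of dimension $k+1$ that is transverse to the strata away from $0$. For small balls $O$ about $0$, the pair $(O-\De,\,O\cap\Lambda-\De)$ is $k$-connected.

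\smallskip
The algebraic locus $M_0$ need not be transverse to the strata. The next lemma shows that this does no harm in our range of dimensions.

\begin{lemma}\label{push}
Every compact subset of $M_0$ has a neighborhood $N$ in $M$ such that, for $j\le k$, each map $(D,\p D)\to(N\cap W,N\cap W_0)$ can be compressed within $W$ into $W_0$.
\end{lemma}
\proof{}
The polynomials of degree $<m$ surject onto every quotient ring of $\C[z,u]$ of dimension $\le m$. The tangent space $T_f\Aa$ contains all polynomials of degree $\le d-1$. In case (b), $T_f\Aa+\C f$ contains all those of degree $\le d$. Since $d\ge4$, in both cases $T_f\Aa$ surjects onto every quotient of $\C[z,u]/(f)$ of dimension $\le k+1$.

Applied to the Tjurina algebras, this shows that $\ka|_\Aa$ is a submersion wherever $\mu\le k$. It also shows that the analytic set $\Aa'=\{\mu>k\}$ has codimension $>k$ in $\Aa$. Indeed, at a general point of a component of $\Aa'$ the number $\mu$ is locally constant along that component. Its tangent vectors therefore lie in the equisingularity ideals, whose total colength exceeds $k$.

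We claim that each point of $M_0$ has arbitrarily small neighborhoods $O$ in $M$ for which $(O\cap W,O\cap W_0)$ is $k$-connected. Choose coordinates on ${\rm Def}$ and a complex complement $Q$ to the image of $d\ka|_\Aa$. Consider
$$
\ka':\R^j\times\Aa\times Q\times\R^m\to{\rm Def},\qquad(y,f,q,x)\mapsto\ka(f)+q,
$$
where $m$ is chosen so that the source has the dimension of $M$. The submersions $\ka$ and $\ka'$ agree on $M_0$. They therefore differ by a local diffeomorphism that fixes $M_0$. (Complete each to a chart, first by functions that agree on $M_0$ and immerse it together with $\ka$, and then by functions that vanish on $M_0$.) So we may replace $(M,M_0)$ by the complex analytic pair $(\Aa\times Q,\Aa)$.

At a point outside $\Aa'$ we have $Q=0$, and the claim is clear. At a point of $\Aa'$, take a general linear subspace $\Lambda\subset\Aa$ of dimension $k+1$ through the point, in local coordinates. Away from the point it misses $\Aa'$ and is transverse to the strata, both in $\Aa$ and in $\Aa\times Q$. Applying (B) in each of these two spaces proves the claim.

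Finally, take $N$ very small and triangulate $D$ finely. Compress the simplices into $W_0$ in order of dimension, leaving $\p D$ fixed. At each stage a simplex, together with the homotopy already chosen on its boundary, is to lie in one of the sets $O$. This is arranged by choosing $k+1$ successively finer finite covers of the compact set by such sets before choosing $N$.\QED

\proof{ of Proposition~\ref{key}}
It suffices to compress the map of Proposition~\ref{moduli}(ii) into $W_0$. For then we may apply the map $(W,W_0)\to(\Hh_S,\Uu_S)$ of \S2.2, noting that the functions $\nu$ for which a given curve is holomorphic form a convex set.

Let $N$ be given by Lemma~\ref{push} for $M_0\cap\{h\le3\}$. By Sard's theorem we can choose $c\in(5/2,3)$ and a small $\eta>0$ such that $\{h\le3,\rho\le\eta\}\subset N$, and such that $\eta$, $c$ and $(\eta,c)$ are regular values of $\rho$, $h$ and $(\rho,h)$ on every stratum of $\{\rho>0\}$. Let $\beta$ be a positive nonincreasing function, equal to $4$ on $(-\infty,2]$ and to a small constant $\eta'$ on $[5/2,\infty)$. Consider
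$$
H=\frac{\rho-\eta}{\beta(h)}\qquad\mbox{on the compact set }\ Z=\{h\le c,\ 0\le H\le1\}.
$$
Where $h\ge5/2$ we have $\eta\le\rho\le\eta+\eta'$. So for small $\eta'$ there are no critical points on or near the face $h=c$. There are none near the face $H=0$ either.

At the points of $Z$ with $\mu\le k$,
$$
dH(\tau)=\frac{d\rho(\tau)-H\beta'(h)\,dh(\tau)}{\beta(h)}\le-\frac14 .
$$
Because the vectors $\tau$ are bounded, $dH(\tau)$ remains negative after a $C^1$-small perturbation of $H$. We may thus perturb $H$, away from those two faces, to a Morse function whose critical points all have $\mu>k$. They lie on strata of complex codimension $>k$.

Our disc lies in $\{H<2/3\}$. By (A), for any regular value $s\in(2/3,1)$, the set $W\cap\{h\le c,H\le s\}$ is obtained from $W\cap\{h\le c,\rho\le\eta\}$ by attaching cells of dimension $>k$. Hence the disc can be deformed rel boundary into $N\cap W$. Lemma~\ref{push} completes the proof.\QED

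\section{A torus of symplectic curves}

The singular points of a plane curve can be smoothed symplectically independently of one another, even when they impose dependent conditions on algebraic curves. We use this to prove Theorem~\ref{main}(ii). Let $\Mod$ be the mapping class group of a smooth curve of degree $d$.

\begin{lemma}\label{torus}
Let $C_0$ be a reduced plane curve of degree $d$, with singularities of types $A$ and $D$ and total Milnor number $r$. Suppose that every component of its smooth locus has Euler characteristic $\chi\le0$. Suppose also that at least one branch of each singular point, and both branches of each node, lie on components with $\chi<0$. Then there is a map $T^r\to\Ss_d$ whose monodromy $\Z^r\to\Mod$ is injective.
\end{lemma}
\proof{}
For a singular point $p$, the complement of the discriminant in the semiuniversal deformation is aspherical, with fundamental group the Artin group of the Dynkin diagram (Brieskorn; see [De]). Choose connected subdiagrams $\Gamma_1\subset\dots\subset\Gamma_{\mu_p}$, where $\Gamma_i$ has $i$ vertices. Regular neighborhoods of the corresponding vanishing cycles are nested subsurfaces $\Phi_{p,i}$ of the Milnor fiber. The first is an annulus, each is obtained from its predecessor by adding a band, and the last is the whole fiber. The Artin group of $\Gamma_i$ has a central element whose monodromy $t_{p,i}$ is a product of positive powers of the Dehn twists about all components of $\p\Phi_{p,i}$; see [Ma].

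These elements commute. So they define a map of $T^{\mu_p}$ into the complement of the discriminant, which by weighted homogeneity can be taken arbitrarily near $0$. Cut off the corresponding perturbations of the local equation of $C_0$ in a small ball about $p$. Where the cutoff varies, the curve is smooth and the change is $C^1$-small. Doing this at all $p$ gives a family $T^r\to\Ss_d$ with monodromies $t_{p,i}$.

The circles in the $\p\Phi_{p,i}$ cut the smoothed curve into annuli and pieces with $\chi<0$. Thus all are essential, and two are isotopic only if a chain of these annuli joins them. Choose $c_{p,i}\subset\p\Phi_{p,i}$ with a piece of negative Euler characteristic on its outer side. For $i<\mu_p$ use the pair of pants in $\Phi_{p,i+1}-\Phi_{p,i}$, and for $i=\mu_p$ use the hypothesis.

A chain of annuli starting at $c_{p,i}$ runs inward. If it crosses $\Phi_{p,1}$ it then stops, because both circles of $\p\Phi_{p,1}$ have pieces with $\chi<0$ outside them. So the twist about $c_{p,i}$ occurs in $t_{p,i}$, and otherwise only in the $t_{p,i'}$ with $i'<i$. Twists about disjoint, nonisotopic essential circles are independent. Hence so are the $t_{p,i}$.\QED

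We need curves with $r>N_d:=d(d+3)/2-8$. The following come from Persson's work on double planes [P]; see also [DP].

For $d=7$ take the line $y=0$ and the conics
$$Q_0=x^2+y^2-z^2,\qquad Q_\pm=Q_0+(x\pm z)^2 .$$
The union has two points $D_{10}$ at $[\pm1:0:1]$, a point $D_6$ at $[0:0:1]$, and two nodes on $Q_+\cap Q_-$. Thus $r=28>27=N_7$. The conic $Q_0$ contains two singular points, the line three, and each $Q_\pm$ four. So Lemma~\ref{torus} applies.

For $d\ge8$ take a smooth conic tangent to the three coordinate lines, and pull it back by $[x^m:y^m:z^m]$, where $m\ge3$. The resulting curve has degree $2m$. Its singularities are $m$ points $A_{m-1}$ on each coordinate line, and these become $D_{m+2}$ when the line is added. Adding two or three lines gives
$$
\begin{array}{lll}
d=2m+2,& r=3m^2+3m+1,& r-N_d=(m-2)^2,\\
d=2m+3,& r=3(m+1)^2,& r-N_d=(m-1)(m-2).
\end{array}
$$
Each component of the pullback maps onto the conic, and so has a singular point of the curve on each coordinate line. Thus every irreducible component contains at least three singular points, and the lemma again applies.

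\medskip
\proof{ of Theorem~\ref{main}(ii)}
Recall that $BG_d$ is the homotopy quotient of $\Ss_d$ by ${\rm PU}(3)$. Let $\widetilde B$ be its cover corresponding to the inverse image of $\Z^r\subset\Mod$. The torus lifts to $\widetilde B$, and the composite $T^r\to\widetilde B\to B\Z^r$ is a homotopy equivalence. Hence $H_r(\widetilde B;{\mathbb Q})\ne0$.

On the other hand, $\Uu_d$ is an affine variety. So is its finite cover given by bases of $H_1(C;\Z/3)$, on which ${\rm PGL}(3,\C)$ acts freely and properly. The quotient is a smooth affine variety of dimension $N_d$. By the Andreotti--Frankel theorem it has the homotopy type of a complex of dimension $\le N_d$. Since it is a finite cover of $\Mm_d$, transfer shows that no cover of $\Mm_d$ has rational homology above degree $N_d$.

Thus $BG_d$ and $\Mm_d$ are not weakly equivalent, which finishes the proof of Corollary~\ref{group}. If $\Uu_d\to\Ss_d$ were a weak equivalence, the induced map of homotopy quotients would be one too.\QED

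\section{Analytic arguments}

In \S4.1 we prove Lemmas~\ref{reduce} and \ref{normal}. The main estimate is in \S4.2, and Proposition~\ref{moduli} is proved in \S4.3. We write $\si$ for the curvature form of $\Oo(1)$, and use it as the area form on $\PP^1$.

\subsection{Making a family fibered}

A smooth family of surfaces in $Y$ can be written as $(g_y,u_y):\Si\to Y$. Here $\Si$ is a fixed closed surface, $g_y:\Si\to\PP^1$ is the projection, and $u_y$ is a section of $g_y^*\Oo(n)$. Let $\Crit\subset D\times\Si$ be the set of critical points of the $g_y$.

\begin{lemma}\label{hol}
Suppose that the $g_y$ are holomorphic branched covers, for a smooth family of complex structures on $\Si$. Suppose that the $(g_y,u_y)$ are embeddings and that $\op u=0$ on $\Crit$. Then $u$ can be deformed through such families, without moving its holomorphic members, until $\op u=0$ near $\Crit\cup g^{-1}(\infty)$. If the family comes from $\Hh$, the deformation lifts to $\Hh$ and preserves $e$.
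\end{lemma}
\proof{}
The cokernel of $\op$ is spanned by forms supported in any given disc. Using a partition of unity in $y$, we get operators $T_y$, bounded as maps $C^{1/2}\to C^{3/2}$ and $L^4\to W^{1,4}$, such that $\op T\beta=\beta$ on a fixed neighborhood of $\Crit\cup g^{-1}(\infty)$.

Let $\chi$ equal $1$ near $\Crit$, have support in its $\eta$-neighborhood, and satisfy $|d\chi|\le c/\eta$. As $\eta\to0$, the form $\chi\op u$ tends to $0$ uniformly with bounded Lipschitz norm, and hence tends to $0$ in $C^{1/2}$. So $u-sT(\chi\op u)$, $0\le s\le1$, is a $C^1$-small deformation that makes $u$ holomorphic near $\Crit$.

Repeat this with a cutoff about $g^{-1}(\infty)$. Now $\chi\op u\to0$ in $L^4$, so the correction is $C^0$-small. It is holomorphic, and hence $C^1$-small, on a fixed neighborhood of $\Crit$. Since $g$ is a local diffeomorphism elsewhere, the surfaces stay embedded.

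For a family from $\Hh$ the second step is not needed. In the first, construct $T$ for the bundle $g^*(\Oo(n)(-\infty))$, so that $e$ is unchanged. The quotient $\op u/\overline{dg}$ remains smooth and zero near $g^{-1}(\infty)$. Extending it from the surface to $\C^2$ gives the functions $\nu$.\QED

Lemma~\ref{normal} follows. First smooth the family by the implicit function theorem, and make it algebraic on a collar of $\p D$. Then apply Lemma~\ref{hol}, choosing the last extension $\nu$ to vanish near the tangencies.

\medskip
\proof{ of Lemma~\ref{reduce}}
Let $m_r$ be multiplication by $r>0$ in the fibers of $Y$. We have
$$m_r^*\om=\alpha_r\,\pi^*\si+\vartheta_r .$$
Here $\alpha_r$ is a function with a positive lower bound independent of $r$. The form $\vartheta_r$ is positive on fibers, its kernel is the horizontal distribution of the Hermitian connection, and it tends to $0$ on compact subsets of $Y$ as $r\to0$.

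Call a closed oriented surface in $Y$ {\it positive} if $\pi^*\si\ge0$ on it, with equality only where it is positively tangent to a fiber. Near such points every $\vartheta_r$ is positive on the surface. So, as in Thurston's construction, $m_r$ makes any compact family of positive surfaces symplectic for small $r$. The curves in $\Hh$ are positive.

Let $C_y$ be a smooth family $(D,\p D)\to(\Ss,\Uu)$ that is algebraic near $\p D$.

\step{Step 1: straightening the ruling.}
Choose $\om$-tame structures $J_{y,s}$, $0\le s\le1$, such that $C_y$ is $J_{y,1}$-holomorphic. Take them standard near $E$, and standard everywhere when $(y,s)$ is near $\p'=(\p D\times[0,1])\cup(D\times0)$.

A simple holomorphic sphere other than $E$, in class $aE+bF$, satisfies $(a-1)(2b-na-2)\ge0$ by adjunction. If $a<0$ this gives $b\le0$, and the area would be negative. So the fiber class $F$ cannot decompose. Hence the $J_{y,s}$-spheres in class $F$ form a smooth fibration over $E$, depending smoothly on $(y,s)$; see [G], [M1]. Choose diffeomorphisms $\phi_{y,s}$ that fix $E$, take this fibration to $\pi$, and equal the identity near $\p'$. Put $C'_y=\phi_{y,1}(C_y)$. These surfaces are positive.

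We claim that the families $C_y$ and $m_rC'_y$ are homotopic in $(\Ss,\Uu)$ for small $r$. The forms $\om'=(\phi_{y,s})_*\om$ are positive on fibers, and on horizontal planes near $E$. Thus $\om'\wedge m_r^*\om>0$ for small $r$. Consequently
$$\Omega_{y,s,\theta}=(1-\theta)\,\om+\theta\,\phi_{y,s}^*m_r^*\om,\qquad0\le\theta\le1,$$
are cohomologous symplectic forms. They are positive on $E$, and for $s=1$ on $C_y$. On a collar of $\p'$ they are K\"ahler. There we interpolate linearly so that the path becomes $m_{r^\theta}^*\om$ on $\p'$.

Moser's argument gives diffeomorphisms $\psi_{y,s,\theta}$ preserving $E$, with $\psi^*\om=\Omega$, equal to the identity for $\theta=0$ and to $m_{r^\theta}$ on $\p'$. The maps $\psi_{y,s,1}\phi_{y,s}^{-1}m_r^{-1}$ are then symplectomorphisms, equal to the identity on $\p'$. Applied to $m_rC'_y$, they join it to $\psi_{y,1,1}(C_y)$. The surfaces $\psi_{y,1,\theta}(C_y)$ join this to $C_y$. The claim follows.

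It now suffices to deform $C'_y$, rel $\p D$ and through positive surfaces, to a family coming from $\Hh$. For we can then compress that family into $\Uu$ and apply $m_r$ to the whole homotopy.

\step{Step 2: making the projection holomorphic.}
The projection $g$ of $C'_y$ satisfies $dg\circ I'=I\circ dg$. Here $I'$ and $I$ are the smooth complex structures induced by $J_{y,1}$ on $T\Si$ and on $g^*T\PP^1$. We must make $I$ standard. In local coordinates the equation reads $\op g=\alpha\,\overline{\p g}$ with $|\alpha|<1$. Differentiating gives $|\op(\p g)|\le c|\p g|$, so by Carleman's similarity principle the critical points are isolated.

Cover $D$ by finitely many balls, over each of which $\Crit$ stays inside a fixed union of disjoint discs in $\Si$ that $g$ maps into affine charts. Choose cutoffs $\theta_i$ supported in these balls, with some $\theta_i=1$ at each point of $D$. We treat the balls one at a time. Let $I_s$, $0\le s\le1$, be obtained by multiplying the Beltrami coefficient of $I$ by $1-s\theta_i(y)$.

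Off $\Crit$, the structure $g^*I_s$ has bounded dilatation with respect to $I'$. Cutting off its Beltrami coefficient, we obtain a smooth structure $I'_s$ that equals $g^*I_s$ outside the $\eta$-neighborhood of $\Crit$. On each of our discs, the equation $dg_s\circ I'_s=I_s\circ dg_s$ is a linear system
$$\op g_s=\alpha_1\,\p g_s+\alpha_2\,\overline{\p g_s},\qquad|\alpha_1|+|\alpha_2|\le c<1,$$
with $c$ independent of $\eta$. The map $g$ satisfies it up to a bounded error supported in that neighborhood.

Such a system has a right inverse $L^p\to W^{1,p}$ for some $p>2$, with norm depending only on $c$. It is given by a Neumann series in the Beurling transform [AIM]. So there is a solution $g+\zeta_s$, smooth in all variables, with $\zeta_s\to0$ in $C^0$ as $\eta\to0$. By elliptic regularity $\zeta_s\to0$ in $C^1$ away from $\Crit$. Also $\zeta_s=0$ for those parameters at which $I_s=I$. Cut off $\zeta_s$ near the boundaries of the discs. There the new map $g_s$ is a local diffeomorphism, and we redefine $I'_s=g_s^*I_s$.

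For small $\eta$ the same cover serves at the next stage. After finitely many stages, $I$ is standard. The total change in $g$ is as small as we like in $C^0$, and also in $C^1$ outside any given neighborhood of $\Crit$. Lift it to $Y$ by parallel transport of $u(x)$ along the short geodesic from the original point $g(x)$ to the new one. Near a critical point of the original $g$, the map that sends $(x,z)$ to the transport of $u(x)$ to the fiber over $z$ is a local diffeomorphism. It preserves the orientation of the fibers. Hence the lifted surfaces are embedded and positive.

\step{Step 3: the vertical direction.}
Near $\Crit$ the covariant derivative of $u$ is an orientation preserving isomorphism onto the vertical tangent space. Choose smooth complex structures on the fibers of $Y$ that make it complex linear there. Take them standard outside a compact set, and standard for $y\in\p D$. The normalized solutions of the Beltrami equation on the fibers [AIM] give a fiber preserving isotopy that takes these structures to the standard ones. Afterwards $\op u=0$ on $\Crit$. By Lemma~\ref{hol} we may make $\op u=0$ near $\Crit\cup g^{-1}(\infty)$. Extending $\op u/\overline{dg}$ to a function $\nu$ then gives a family in $\Hh$.\QED

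\subsection{A uniform estimate}

The next lemma is a quantitative form of automatic regularity, proved by H\"ormander's method of weights. What matters is that its constants do not depend on the positions of the branch points.

Let $Z\subset\PP^1$ be finite, and let $g:\Si\to\PP^1-Z$ be a $d$-sheeted covering, possibly disconnected. We pull back all metrics from the base. Let $[z,x]\le1$ be the chordal distance, which is the norm at $z$ of a section of $\Oo(1)$ vanishing at $x$. Put
$$
w(z)=\prod_{x\in Z}[z,x]^{\ga_x},\qquad\mbox{where }\ \ga_x\ge0,\quad\sum\ga_x\le n+\tfrac32 .
$$
A section $\xi$ of $g^*\Oo(n)$ has $d$ values over each point $z$. We consider operators $\op-K$, where $K(z)$ is a real linear matrix acting on these values and producing $(0,1)$-forms.

\begin{lemma}\label{est}
Given $n,d$ and $c_1$, there are $\eps_0,c_2>0$ with the following property. Suppose that $K=K_0+K_1$, where $K_0$ is diagonal, $|K_0|\le c_1$ and $\|K_1\|_{L^4}\le\eps_0$. Then for each $\beta$ with $\beta/w\in L^{5/4}$, the equation $\op\xi-K\xi=\beta$ has a weak solution on $\Si$ with
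$$\|\xi/w\|_{L^2}\le c_2\,\|\beta/w\|_{L^{5/4}} .$$
\end{lemma}
\proof{}
Let $\la$ be a smooth compactly supported section of $g^*\Oo(-n-2)$. Multiply the usual norm on this bundle by $w$, and use the new norm and its Chern connection from now on. The transpose of $\op-K$ is, up to sign, $\op+K^t$. By the Hahn--Banach theorem it suffices to show that
\begin{equation}\label{dual}
\|\la\|_{L^5}\le c\,\|(\op+K^t)\la\|_{L^2}.
\end{equation}
Since $\|K_1^t\la\|_{L^2}\le c\,\eps_0\|\la\|_{L^5}$, we may assume that $K=K_0$. Constants below depend only on $n,d,c_1$.

The new metric has curvature $-a\si$, where $a=n+2-\sum\ga_x\ge\frac12$. Let $\chi$ be a smooth function with $\chi(0)=0$. Stokes' theorem for the form $\chi(|\la|^2)|\la|^{-2}\,{\rm Im}\langle\nabla\la,\la\rangle$ gives
\begin{equation}\label{boch}
a\int\chi(|\la|^2)=\int\chi'(|\la|^2)\,\bigl(|\op\la|^2-|\p\la|^2\bigr).
\end{equation}
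With $\chi(x)=x$ this yields $\|\nabla\la\|_{L^2}^2\le2\|\op\la\|_{L^2}^2$. Apply the Sobolev inequality on $\PP^1$ to the function $(\sum_{g(x)=z}|\la(x)|^2)^{1/2}$. We obtain
\begin{equation}\label{sob}
\|\la\|_{L^5}\le c\,\bigl(\|\la\|_{L^2}+\|(\op+K^t)\la\|_{L^2}\bigr).
\end{equation}

Now suppose that $\|\la\|_{L^2}=1$ and $\|(\op+K^t)\la\|_{L^2}\le s$, where $0<s\le1$. By (\ref{sob}) and H\"older's inequality, there is $c'>0$ such that $|\la|\ge c'$ on a set of area $\ge c'$. Because $K$ is diagonal, $|\op\la|\le|(\op+K^t)\la|+c_1|\la|$ at each point of $\Si$. So (\ref{boch}) with $\chi(x)=\log(1+x/s^2)$ gives
$$
\frac{c'}2\log\Bigl(1+\frac{c'^2}{s^2}\Bigr)\le\int\frac{|\op\la|^2}{s^2+|\la|^2}\le2+2c_1^2\,{\rm area}(\Si).
$$
This bounds $s$ from below. Thus $\|\la\|_{L^2}\le c\|(\op+K^t)\la\|_{L^2}$, and (\ref{dual}) follows from (\ref{sob}).\QED

\subsection{Proof of Proposition~\ref{moduli}}

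The choices are made in the order $\de$, $\eps$, $V$, and then the norm on $V$. Note that $|t|\le4$ throughout.

\step{Step 1: the choice of $\de$.}
In a unitary frame, $|f|$ is comparable to $\prod(1+|u_i|)$. A variation $\xi=(\xi_i)$ of the roots gives $\dot f=-\sum\xi_i\,f/(u-u_i)$. Hence
\begin{equation}\label{theta}
|\dot f|\le c\,|\xi|\,|f|,\qquad|d\Theta(\dot f)|\le c_3\|\xi\|_{L^2},
\end{equation}
with constants depending only on $d$.

Let $c_1$ be a bound for $4|d_u\nu_y|$, where $d_u$ is the real derivative along the fiber, and take $\eps_0,c_2$ from Lemma~\ref{est}. We shall use weights with $\ga_\infty\le2$ and $\sum_{x\ne\infty}\ga_x\le3/2$. Since $\frac54\cdot\frac32<2$, H\"older's inequality bounds $\|[z,\infty]^2/w\|_{L^{5/4}}$ independently of $Z$. The $\nu_y$ have a common compact support. So there is $c_4$ such that $\|\beta/w\|_{L^{5/4}}\le c_4$ whenever
\begin{equation}\label{rhs}
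|\beta|\le\sup_{y,u}|\nu_y(z,u)\,d\bar z|+[z,\infty]^2
\end{equation}
on every sheet.

Let $f_y$ be the polynomial with zero set $C_y$. It is smooth, because $C_y$ is a complex curve near its tangencies with fibers. Choose $\de$ so that $\de c_2c_3c_4\le1$, and so that $\de\Theta(f_y)+\de\varphi(y,b(f_y))\le1$ for $y\in D$.

\step{Step 2: the choice of $\eps$.}
For small $\eps$, a root $u_i$ of $f_y$ within $c_0\eps$ of another root lies close to a tangency. Then $\nu_y$ vanishes both at $u_i$ and at $R^\eps(u)_i$. For all other roots $R^\eps(u)_i=u_i$. So $f_y$ solves (\ref{eq}) with $t=1$ and $v=0$. On a collar of $\p D$, where $\nu_y=0$, let $t$ decrease to $0$. This proves (ii).

Let $M^\eps$ be the set of solutions with $v=0$ and $h\le4$. By (\ref{theta}) they satisfy $|\op f|\le c|f|$, uniformly in $\eps$. They are also uniformly bounded. Otherwise, by elliptic estimates, a sequence $f/\sup|f|$ would converge uniformly to a nonzero limit with $\sup|f|\to\infty$, and $\Theta$ would tend to infinity. Thus they are bounded in $W^{1,4}$ uniformly in $\eps$. By bootstrapping, each $M^\eps$ is compact in $C^\infty$. The same argument gives compactness when $v$ ranges over a closed ball in $V$.

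Over the set where the roots are distinct, the linearization of (\ref{eq}) in $f$ is $\op\xi-K\xi$. Write $K=K_0+K_1$, where $K_0$ is diagonal with entries $t\,d_u\nu_y(z,u_i)\,d\bar z$. On $M^\eps$, Lemma~\ref{R} shows that $K_1$ is bounded independently of $\eps$. It vanishes unless two roots are within $c_0\eps$ of each other. We claim that the area of the set of such $z$ tends to $0$ with $\eps$, uniformly on $M^\eps$.

By symmetry and the bound on $dR$, we have $|R^\eps(u)_i-R^\eps(u)_{i'}|\le c|u_i-u_{i'}|$. So the discriminant $\De=\prod_{i<i'}(u_i-u_{i'})^2$ satisfies $|\op\De|\le c|\De|$. Any sequence of solutions with $\eps\to0$ has a subsequence converging uniformly and weakly in $W^{1,4}$. The discriminant of the limit satisfies the same inequality. The limit is holomorphic near $\infty$, and its jet lies in $\Ee$ because $\varphi$ is proper. So its discriminant is not identically zero, and by the similarity principle it has finitely many zeros. This proves the claim.

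We may therefore fix $\eps$ so that $\|K_1\|_{L^4}\le\eps_0/2$ on $M^\eps$.

\step{Step 3: the choice of $V$.}
Consider a point of $M^\eps$. Any smooth form with compact support in $\{z\in\C:\De(z)\ne0\}$ is the value along $f$ of an auxiliary field. The inhomogeneous linearized equation can be solved on small discs about $\infty$ and the zeros of $\De$. Hence finitely many auxiliary fields span its cokernel.

Next, near a singular point $p$, vary the centered polynomial $F_p$ holomorphically, keeping its mean and the other clusters fixed. This solves the homogeneous linearized equation locally. These variations are all polynomials in $u$ of degree $\le m-2$, and by division by $\p_uF_p$ they span the Tjurina algebra. Near $\infty$, any holomorphic variation is a local solution. Cut off these local solutions on annuli where $\De\ne0$, and absorb the errors by auxiliary fields. Then $(\ka,f(\infty))$ becomes a submersion on the space of solutions of (\ref{eq}).

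These conditions are open and persist when $V$ is enlarged. So one space $V$ serves along all of the compact set $M^\eps$. Multiply its norm by a large constant. Then $\{h\le4\}$ lies in as small a neighborhood of $M^\eps$ as we wish, which gives (i). We can also arrange that $\|K_1\|_{L^4}\le\eps_0$ on $M$, and that fields with $|v|\le1$ contribute forms of size at most $[z,\infty]^2$ to the equation for each root.

\step{Step 4: the vectors $\tau$.}
Take a point of $M$ with $\rho>0$ and $\mu\le k$. Set $\dot y=0$ and $(\dot t,\dot v)=-(t,v)/\rho$. Let $Z$ consist of $\infty$ and the zeros of $\De$, and let $\Si$ be the part of $C_f$ over $\PP^1-Z$. We must solve $\op\xi-K\xi=\beta$, where $\beta$ comes from $(\dot t,\dot v)$ and satisfies (\ref{rhs}). Use the weight
$$
w=[z,\infty]^{\,l+1}\prod_p[z,z_p]^{(\mu_p-1)/2},
$$
where $p$ runs over the singular points. The finite exponents sum to at most $(k-1)/2\le3/2$. The total is at most
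$$l+1+\tfrac{k-1}2=\tfrac52\le n+\tfrac32$$
in both cases (a) and (b). Lemma~\ref{est} gives a solution with $\|\xi\|_{L^2}\le\|\xi/w\|_{L^2}\le c_2c_4$.

The corresponding $\dot f$ lies in $L^2$ and solves the linearization of (\ref{eq}) off $Z$. That equation has smooth coefficients, and isolated singularities of $L^2$ solutions are removable. So $\dot f$ is a smooth solution on $\PP^1$. Near $\infty$ it is holomorphic, and $\dot f/w\in L^2$ forces its $l$-jet to vanish. Hence $\tau=(0,\dot t,\dot v,\dot f)$ is tangent to $M$, and $d\varphi(\tau)=0$. By (\ref{theta}),
$$d\rho(\tau)=-1,\qquad dh(\tau)\le-1+\de c_2c_3c_4\le0 .$$
Moreover $|\dot y|+|\dot t|+|\dot v|+\|\dot f\|_{L^2}$ is a continuous norm on $TM$, and in this norm $\tau$ is bounded over compact sets.

It remains to show that $d\ka(\tau)=0$, that is, that each holomorphic germ $\dot F_p$ lies in the Tjurina ideal. On the $i$th sheet of $\{F_p=0\}$ we have $\dot F_p=-(\xi_i-\hat\xi)\,\p_uF_p$, where $\hat\xi$ is the mean of $\xi$ over the cluster. Therefore the $1$-form
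$$
|z-z_p|^{-(\mu_p-1)/2}\;\dot F_p\,\frac{dz}{\p_uF_p}
$$
is square integrable on this curve. A change of coordinates or of defining equation multiplies the residue form $dz/\p_uF_p$ by a unit. So we may use normal forms.

For $A_m$, write the curve as $x_2^2=x_1^{m+1}$. On it $|z-z_p|\le c|x_1|$, the residue form is $dx_1/x_2$, and $\dot F_p=\alpha(x_1)+x_2\alpha'(x_1)$. Taking the odd part of the form under $x_2\mapsto-x_2$, we find
$$\int|\alpha|^2\,|x_1|^{-(m+1)-(m-1)}\,d^2x_1<\infty .$$
So $x_1^m$ divides $\alpha$, and $\dot F_p$ lies in the Tjurina ideal $(x_2,x_1^m)$.

For $D_4$, the curve is three lines. On each of them the residue form has a double pole, so $\int|\dot F_p|^2|x|^{-7}d^2x<\infty$. Thus $\dot F_p$ vanishes to order $3$ on three distinct lines. It therefore lies in the cube of the maximal ideal, which is contained in the Tjurina ideal. This proves (iii).\QED

\medskip\noindent{\bf References}
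\begin{list}{}{\leftmargin=3.5em\labelwidth=3em\itemsep=1pt}
\item[{[A]}] M. Abreu, Topology of symplectomorphism groups of $S^2\times S^2$, {\it Invent. Math.} {\bf 131} (1998).
\item[{[AGK]}] M. Abreu, G. Granja and N. Kitchloo, Compatible complex structures on symplectic rational ruled surfaces, {\it Duke Math. J.} {\bf 148} (2009).
\item[{[AM]}] M. Abreu and D. McDuff, Topology of symplectomorphism groups of rational ruled surfaces, {\it J. Amer. Math. Soc.} {\bf 13} (2000).
\item[{[AB]}] E. Artal Bartolo, Topology of complex plane curves: braid monodromy, local and global problems, arXiv:2604.26596.
\item[{[AIM]}] K. Astala, T. Iwaniec and G. Martin, {\it Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton (2009).
\item[{[De]}] P. Deligne, Les immeubles des groupes de tresses g\'en\'eralis\'es, {\it Invent. Math.} {\bf 17} (1972).
\item[{[DP]}] A. Dimca and P. Pokora, Maximizing curves viewed as free curves, {\it Int. Math. Res. Not.} (2023).
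\item[{[Do]}] S. K. Donaldson, Polynomials, vanishing cycles and Floer homology, in {\it Mathematics: Frontiers and Perspectives}, Amer. Math. Soc. (2000).
\item[{[GM]}] M. Goresky and R. MacPherson, {\it Stratified Morse Theory}, Springer (1988).
\item[{[GLS]}] G.-M. Greuel, C. Lossen and E. Shustin, {\it Introduction to Singularities and Deformations}, Springer (2007).
\item[{[G]}] M. Gromov, Pseudo holomorphic curves in symplectic manifolds, {\it Invent. Math.} {\bf 82} (1985).
\item[{[HL]}] H. Hamm and L\^e D. T., Un th\'eor\`eme de Zariski du type de Lefschetz, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 6} (1973).
\item[{[HLS]}] H. Hofer, V. Lizan and J.-C. Sikorav, On genericity for holomorphic curves in four-dimensional almost-complex manifolds, {\it J. Geom. Anal.} {\bf 7} (1997).
\item[{[L]}] M. L\"onne, Fundamental groups of projective discriminant complements, {\it Duke Math. J.} {\bf 150} (2009).
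\item[{[Ma]}] M. Matsumoto, A presentation of mapping class groups in terms of Artin groups and geometric monodromy of singularities, {\it Math. Ann.} {\bf 316} (2000).
\item[{[M1]}] D. McDuff, The structure of rational and ruled symplectic $4$-manifolds, {\it J. Amer. Math. Soc.} {\bf 3} (1990).
\item[{[M2]}] D. McDuff, Almost complex structures on $S^2\times S^2$, {\it Duke Math. J.} {\bf 101} (2000).
\item[{[P]}] U. Persson, Horikawa surfaces with maximal Picard numbers, {\it Math. Ann.} {\bf 259} (1982).
\item[{[Se]}] P. Seidel, Lectures on four-dimensional Dehn twists, in {\it Lecture Notes in Math.} {\bf 1938}, Springer (2008).
\item[{[Sh]}] V. Shevchishin, Pseudoholomorphic curves and the symplectic isotopy problem, arXiv:math/0010262.
\item[{[ST]}] B. Siebert and G. Tian, On the holomorphicity of genus two Lefschetz fibrations, {\it Ann. of Math.} {\bf 161} (2005).
\item[{[Si]}] J.-C. Sikorav, The gluing construction for normally generic $J$-holomorphic curves, {\it Fields Inst. Commun.} {\bf 35} (2003).
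\end{list}
\end{document}
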